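\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}

\begin{document}

\title{Markov's inequality, Green function and capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Ohsawa--Takegoshi extension theorem, we show that a compact set in $\mathbb C^n$ satisfies Markov's inequality if and only if its pluricomplex Green function is H\"older continuous. This answers a question of Ple\'sniak. The optimal modulus of continuity for the Markov exponent $m$ is $r^{1/m}$ when $n=1$ and $r^{1/m}|\log r|^{1-1/m}$ when $n\ge2$. As applications, we characterize the Markov subsets of $\mathbb R$ by a capacity density and extend the Carleson--Totik theorem to $\mathbb C^n$. A conjecture of Chen on the Bergman distance is also proved.
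\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a nonempty compact set in $\mathbb C^n$ and let $\mathcal L$ be the class of plurisubharmonic (psh) functions $u$ on $\mathbb C^n$ with $u\le \log^+|z|+O(1)$. The (pluricomplex) Green function of $E$ with pole at infinity is
$$
V_E(z):=\sup\{u(z):u\in\mathcal L,\ u|_E\le0\},
$$
and its modulus of continuity is
$$
\omega_E(r):=\sup_{E_r}V_E,\qquad E_r:=\{z:d(z,E)\le r\}.
$$
For $n=1$, Wiener's criterion decides whether $\omega_E(r)\to0$ as $r\to0$. Carleson--Totik \cite{CT} and Chen \cite{Chen} obtained the rates $r^\beta$ and $|\log r|^{-\beta}$ from density conditions on the logarithmic capacity $\mathcal C_l$. For general sets these are only sufficient conditions, and they are confined to one variable. Chen pointed out that the Ohsawa--Takegoshi theorem carries estimates of the Bergman kernel to higher dimensions, while a comparable tool for Green functions is lacking. We shall see that the same theorem does control $V_E$, and that it leads to necessary and sufficient conditions for both rates in every dimension.

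Let $\mathcal P_k$ be the space of holomorphic polynomials of degree $\le k$ and set $\|p\|_E=\max_E|p|$. The {\it Markov factor} $M_k=M_k(E)\le\infty$ is the least constant such that
$$
\|\partial_vp\|_E\le M_k\|p\|_E,\qquad p\in\mathcal P_k,\ v\in\mathbb C^n,\ |v|=1.
$$
One calls $E$ a {\it Markov set} if there are constants $M>0$ and $m\ge1$ with
\begin{equation}\label{eq:Markov}
M_k\le Mk^m,\qquad k\ge1.
\end{equation}
This property governs polynomial approximation and extension of smooth functions, as well as Sobolev type inequalities on $E$ (cf. \cite{PP}, \cite{Pl}, \cite{BM}). By Cauchy's estimate, it holds whenever $V_E$ is H\"older continuous.

The converse is an old problem which goes back to Ple\'sniak (cf. \cite{Pl}; see \cite{BB} for its history). Totik \cite{Totik} verified it for a class of Cantor sets. Bia\l as-Cie\.z \cite{Bi} proved that planar Markov sets are not polar, and Bia\l as-Cie\.z--Eggink \cite{BE} proved that Markov subsets of $\mathbb R$ are regular. Baran--Bia\l as-Cie\.z \cite{BB} showed that H\"older continuity is equivalent to a stronger inequality, involving derivatives of all orders. To the best of our knowledge, it was not known whether a Markov set in $\mathbb C$ must be regular, or whether a Markov set in $\mathbb C^2$ can be pluripolar.

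Our main result is the following

\begin{theorem}\label{th:main}
A compact set $E\subset\mathbb C^n$ is a Markov set if and only if\/ $V_E$ is H\"older continuous. More precisely, \eqref{eq:Markov} implies
\begin{equation}\label{eq:main}
\omega_E(r)\lesssim r^{1/m}|\log r|^{1-1/m},\qquad 0<r\le1/2.
\end{equation}
\end{theorem}

In particular, Markov sets are regular and non-pluripolar. Moreover, the infimum of the Markov exponents of $E$ is the reciprocal of the supremum of the H\"older exponents of $V_E$. In several variables the estimate \eqref{eq:main} is optimal, including the power of the logarithm.

\begin{theorem}\label{th:sharp}
For every $n\ge2$ and $m>1$ there is a compact set $E\subset\mathbb C^n$ which satisfies \eqref{eq:Markov} for some $M$, such that
$$
\omega_E(r)\asymp r^{1/m}|\log r|^{1-1/m},\qquad 0<r\le 1/2.
$$
\end{theorem}

On the other hand, the logarithm disappears in one variable.

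\begin{theorem}\label{th:plane}
If a compact set $E\subset\mathbb C$ satisfies \eqref{eq:Markov}, then
$$
\omega_E(r)\le C_m(Mr)^{1/m},\qquad r>0,
$$
where $C_m$ depends only on $m$.
\end{theorem}

\begin{remark}
Cauchy's estimate on discs of radius $(j/k)^m/M$ now gives
$$
\|p^{(j)}\|_E\le \frac{(e^{C_m}Mk^m)^j}{(j!)^{m-1}}\,\|p\|_E,\qquad p\in\mathcal P_k.
$$
In the terminology of \cite{BB}, the inequalities of A. Markov and of V. Markov with exponent $m$ are thus equivalent in $\mathbb C$. Since the latter is equivalent to $\omega_E(r)\lesssim r^{1/m}$ $($cf. \cite{BB}$)$, Theorem \ref{th:sharp} shows that they are not equivalent when $n\ge2$ and $m>1$.
\end{remark}

Polynomial growth of $M_k$ is not essential for the method. We also have a regularity test in the form of a series.

\begin{theorem}\label{th:series}
Let $E\subset\mathbb C^n$ be a compact set.
\begin{enumerate}
\item[$(1)$] If\/ $\sum k^{-2}\log M_k<\infty$, then $V_E$ is continuous. If moreover $\mathrm{diam}\,E\le1$, then
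$$
\omega_E(1/M_k)\le C_n\sum_{l\ge k}\frac{\log M_l}{l^2},\qquad k\ge2n.
$$
\item[$(2)$] Let $\beta>0$. Then $\omega_E(r)=O(|\log r|^{-\beta})$ as $r\to0$ if and only if\/ $\log M_k=O(k^{1/(1+\beta)})$.
\end{enumerate}
\end{theorem}

For the (negative) Green function $g_\Omega$ of a planar domain, with boundary distance $\delta_\Omega$, this characterizes the two estimates studied in \cite{Chen}.

\begin{corollary}\label{cor:domain}
Let $\Omega\subset\mathbb C$ be a bounded domain, $z_0\in\Omega$, and $E:=\{0\}\cup\{(\zeta-z_0)^{-1}:\zeta\in\Omega^c\}$.
\begin{enumerate}
\item[$(1)$] For $0<\beta\le1$, one has $-g_\Omega(\cdot,z_0)\lesssim\delta_\Omega^\beta$ near $\partial\Omega$ if and only if $M_k(E)=O(k^{1/\beta})$.
\item[$(2)$] For $\beta>0$, one has $-g_\Omega(\cdot,z_0)\lesssim|\log\delta_\Omega|^{-\beta}$ near $\partial\Omega$ if and only if\/ $\log M_k(E)=O(k^{1/(1+\beta)})$.
\end{enumerate}
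\end{corollary}

Next we turn to geometric conditions. Write $\mathbb D_t(a)=\{z\in\mathbb C:|z-a|<t\}$, $\mathbb D_t=\mathbb D_t(0)$ and $\mathbb D=\mathbb D_1$. The following notions are taken from \cite{Chen}, where $F=\Omega^c$.

\begin{definition}
Let $F\subset\mathbb C$ be closed, $\varepsilon>0$, $0<\lambda<1$ and $\gamma\ge1$. For $a\in F$ put
$$
\mathcal N_a^k(F,\varepsilon,\lambda,\gamma):=\left\{j\in\{1,\dots,k\}:\mathcal C_l\left(F\cap\overline{\mathbb D}_{\lambda^j}(a)\right)\ge\varepsilon\lambda^{\gamma j}\right\},
$$
and omit $\gamma$ when $\gamma=1$. The weak capacity densities of $F$ are
\begin{align*}
\mathcal D_W(F,\varepsilon,\lambda)&:=\liminf_{k\to\infty}\frac1k\inf_{a\in\partial F}|\mathcal N_a^k(F,\varepsilon,\lambda)|,\\
\mathcal D_W(F,\varepsilon,\lambda,\gamma)&:=\liminf_{k\to\infty}\frac1{\log k}\inf_{a\in\partial F}\sum_{j\in\mathcal N_a^k(F,\varepsilon,\lambda,\gamma)}\frac1j\qquad(\gamma>1).
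\end{align*}
\end{definition}

Theorem \ref{th:main}, combined with a uniform version of the pointwise criterion of Carleson--Totik, gives a Wiener type description of all Markov sets on the line.

\begin{theorem}\label{th:real}
A compact set $E\subset\mathbb R$ is a Markov set if and only if\/ $\mathcal D_W(E,\varepsilon,\lambda)>0$ for some $\varepsilon,\lambda$.
\end{theorem}

Since \eqref{eq:Markov} involves only first derivatives, it can be tested on complex lines. Hence one-dimensional capacities control the pluricomplex Green function.

\begin{theorem}\label{th:slice}
Let $E\subset\mathbb C^n$ be compact. Suppose there are $\varepsilon,c>0$, $0<\lambda<1$ and $k_0\in\mathbb Z^+$ with the following property. For every $a\in E$ there exist unit vectors $v_1,\dots,v_n$ with $|\det(v_1,\dots,v_n)|\ge\varepsilon$, such that the slices $F_i:=\{\zeta\in\mathbb C:a+\zeta v_i\in E\}$ satisfy
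$$
|\mathcal N_0^k(F_i,\varepsilon,\lambda)|\ge ck,\qquad k\ge k_0,\ 1\le i\le n.
$$
Then $V_E$ is H\"older continuous.
\end{theorem}

\begin{remark}
The directions may depend on $a$ in an arbitrary way. For $n\ge2$ the union of the $n$ lines through $a$ is pluripolar, so the hypothesis at a single point gives no regularity at that point.
\end{remark}

Finally, we consider the Bergman distance $d_B$. Under the assumption below, Chen \cite{Chen} proved $d_B\gtrsim\log\log|\log\delta_\Omega|$ and conjectured that one logarithm can be dropped. See \cite{XZ}, \cite{Zheng} for related results on weakly uniformly perfect domains, and \cite{CX} for the triple logarithmic bound in $\mathbb C^n$. We confirm the conjecture by an argument independent of the rest of the paper.

\begin{theorem}\label{th:dist}
Let $\Omega\subset\mathbb C$ be a bounded domain and $z_0\in\Omega$. If\/ $\mathcal D_W(\Omega^c,\varepsilon,\lambda,\gamma)>0$ for some $\varepsilon,\lambda$ and $\gamma>1$, then
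$$
d_B(z_0,z)\gtrsim\log|\log\delta_\Omega(z)|\qquad\text{as }z\to\partial\Omega.
$$
\end{theorem}

Let us explain the proof of Theorem \ref{th:main}. Markov's inequality controls polynomials of degree $k$ at distance $k^{-m}$ from $E$, whereas the value of $V_E$ at any point involves all degrees. We therefore compare $E_r$ with $E_{r/2}$, instead of with $E$. At this resolution a function in $\mathcal L$ can be replaced by a single polynomial of degree $k$, with an error $O(|\log r|/k)$. This replacement is the idea behind Demailly's approximation theorem \cite{De}. For a suitable choice of $k=k(r)$, the errors are summable over dyadic scales.

\section{Green function and Markov factors}

We collect here some elementary facts (cf. \cite{Klimek}, \cite{Ransford}). Clearly $V_E\ge0$ and $V_E|_E=0$. Dilations act by
\begin{equation}\label{eq:scale}
M_k(tE)=M_k(E)/t,\qquad \omega_{tE}(tr)=\omega_E(r).
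\end{equation}
The sequence $M_k$ is nondecreasing, and
\begin{equation}\label{eq:lower}
M_k\ge k/\mathrm{diam}\,E.
\end{equation}
To see this, take $a,b\in E$ with $|b-a|=\mathrm{diam}\,E$ and differentiate $\langle z-a,b-a\rangle^k$ at $b$. (If $E$ is a point, then $M_k=\infty$.)

The next observation is due to B\l ocki (cf. \cite{Siciak}). Suppose $\omega_E(r)<\infty$ and $|h|\le r$. If $u\in\mathcal L$ and $u|_E\le0$, then $u(\cdot+h)-\omega_E(r)$ has the same two properties. Hence $V_E$ is finite everywhere and
\begin{equation}\label{eq:modulus}
|V_E(z)-V_E(w)|\le\omega_E(|z-w|),\qquad z,w\in\mathbb C^n.
\end{equation}
In particular, $\omega_E$ is subadditive.

By the definition of $V_E$ we have $|p|\le e^{kV_E}$ for $p\in\mathcal P_k$ with $\|p\|_E\le1$. Thus Cauchy's estimate gives
\begin{equation}\label{eq:Cauchy}
M_k\le r^{-1}e^{k\omega_E(r)},\qquad r>0.
\end{equation}
In the other direction, $\|\partial_v^jp\|_E\le M_k^j\|p\|_E$ for all $j$, so that Taylor's formula on complex lines gives
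\begin{equation}\label{eq:Taylor}
\|p\|_{E_r}\le e^{M_kr}\|p\|_E,\qquad p\in\mathcal P_k.
\end{equation}

Now let $n=1$ and suppose $V_E$ is continuous. Then
\begin{equation}\label{eq:potential}
V_E(z)=\int\log|z-\zeta|\,d\mu(\zeta)-\log\mathcal C_l(E),
\end{equation}
where $\mu$ is the equilibrium measure of $E$. For $a\in E$ let $N_a(t)$ be the mean of $V_E$ over $\partial\mathbb D_t(a)$. Since $V_E(a)=0$, we have
\begin{equation}\label{eq:N}
N_a(t)=\int\log^+\frac t{|\zeta-a|}\,d\mu(\zeta),
\end{equation}
and therefore
\begin{equation}\label{eq:Jensen}
N_a(R)-N_a(t)\le\mu\left(\overline{\mathbb D}_R(a)\right)\log\frac Rt,\qquad 0<t<R.
\end{equation}
If $H$ is the Poisson integral of $V_E$ in $\mathbb D_{2t}(a)$, then Harnack's inequality yields
\begin{equation}\label{eq:Harnack}
V_E\le H\le3N_a(2t)\qquad\text{on }\overline{\mathbb D}_t(a).
\end{equation}

\section{Estimates of plurisubharmonic functions}

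We use the Ohsawa--Takegoshi theorem \cite{OT} in the following form. Let $\varphi$ be psh on $\mathbb C^l$, and let $h$ be holomorphic on $\{z_l=0\}$ with $\int|h|^2e^{-\varphi}<\infty$. Then $h$ has an entire extension $\widetilde h$ with
\begin{equation}\label{eq:OT}
\int_{\mathbb C^l}\frac{|\widetilde h|^2e^{-\varphi}}{(1+|z_l|^2)^2}\le C\int_{\{z_l=0\}}|h|^2e^{-\varphi},
\end{equation}
where $C$ is a numerical constant. For $l=1$ the last integral means the value at $0$.

\begin{lemma}\label{lm:OT}
Let $\psi$ be psh on $\mathbb C^n$, with $\psi\le s\log^+|z|+O(1)$ for some $s\ge0$, and let $\psi(z_0)>-\infty$. Then there is a polynomial $f$ of degree at most $s+n$ such that $f(z_0)=e^{\psi(z_0)}$ and
\begin{equation}\label{eq:L2}
\int_{\mathbb C^n}\frac{|f|^2e^{-2\psi}}{(1+|z-z_0|^2)^{2n}}\le C_n.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $z_0=0$. Extend the constant $e^{\psi(0)}$ successively along $\{0\}\subset\mathbb C\subset\dots\subset\mathbb C^n$, using \eqref{eq:OT} at the $l$-th step with
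$$
\varphi=2\psi|_{\mathbb C^l}+2\sum_{j<l}\log(1+|z_j|^2).
$$
Since $\prod_j(1+|z_j|^2)\le(1+|z|^2)^n$, the resulting entire function $f$ satisfies \eqref{eq:L2}. The mean value inequality on the ball $B(z,|z|)$ gives $|f(z)|^2=O(|z|^{-2n+2s+4n})$ as $z\to\infty$. Hence $f$ is a polynomial of degree at most $s+n$.
\end{proof}

\begin{proposition}\label{prop:basic}
Let $\mathrm{diam}\,E\le1$ and $u\in\mathcal L$, $u\not\equiv-\infty$. Set $S(r):=\max_{E_r}u$. Then
\begin{equation}\label{eq:basic}
S(R)-S(r)\le\frac2k\left(M_kR+n\log\frac1r+C_n\right)
\end{equation}
for all $0<r\le R\le1$ and all integers $k\ge2n$.
\end{proposition}

\begin{proof}
Take $z_0\in E_R$ with $u(z_0)=S(R)$. This value is finite, because $E_R$ has interior points. Apply Lemma \ref{lm:OT} to $\psi=ku/2$. As $k/2+n\le k$, we obtain $f\in\mathcal P_k$ with $f(z_0)=e^{kS(R)/2}$.

Let $a\in E$. On $B(a,r)$ we have $u\le S(r)$ and $|z-z_0|\le3$. The mean value inequality and \eqref{eq:L2} give
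$$
|f(a)|^2\le\frac{n!}{\pi^nr^{2n}}\int_{B(a,r)}|f|^2\le C_n'\,r^{-2n}e^{kS(r)}.
$$
Combining this with \eqref{eq:Taylor}, we get
$$
\frac k2S(R)\le M_kR+\log\|f\|_E\le M_kR+\frac k2S(r)+n\log\frac1r+\frac12\log C_n'. \qedhere
$$
\end{proof}

Since $u$ is upper semicontinuous and $E$ is compact, we also have
\begin{equation}\label{eq:limit}
\lim_{r\to0}S(r)=\max_Eu.
\end{equation}

\section{Growth of the Green function}

\subsection{Proofs of Theorem \ref{th:main} and Theorem \ref{th:series}}
By \eqref{eq:scale} we may assume $\mathrm{diam}\,E\le1$. In both proofs, $u\not\equiv-\infty$ is an arbitrary function in $\mathcal L$ with $u|_E\le0$, and $S(r)=\max_{E_r}u$. All constants are independent of $u$.

\begin{proof}[Proof of Theorem \ref{th:main}]
If $\omega_E(r)\lesssim r^\alpha$ for $r\le1$, then \eqref{eq:Cauchy} with $r=k^{-1/\alpha}$ gives $M_k\lesssim k^{1/\alpha}$.

Conversely, assume \eqref{eq:Markov}. For small $r$ let $k$ be the integer part of $(|\log r|/r)^{1/m}$. Then $k\ge2n$ and $M_kr\le M|\log r|$, so that \eqref{eq:basic} yields
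$$
S(r)-S(r/2)\lesssim\frac{|\log r|}k\lesssim r^{1/m}|\log r|^{1-1/m}.
$$
We apply this to $r,r/2,r/4,\dots$ and add up. By \eqref{eq:limit},
$$
S(r)\lesssim\sum_{j\ge0}(2^{-j}r)^{1/m}(|\log r|+j)^{1-1/m}\lesssim r^{1/m}|\log r|^{1-1/m}.
$$
Taking the supremum over $u$, we obtain \eqref{eq:main} for small $r$, and then for $r\le1/2$ by subadditivity. In view of \eqref{eq:modulus}, $V_E$ is H\"older continuous with every exponent less than $1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:series}]
$(1)$ Put $k_j=2^jk$ and $r_j=1/M_{k_j}$. By \eqref{eq:lower} we have $r_j\le1/2$ and $r_j\downarrow0$. Proposition \ref{prop:basic}, applied with the degree $k_j$, gives
$$
S(r_j)-S(r_{j+1})\le C_n\frac{\log M_{k_{j+1}}}{k_j}\le4C_n\sum_{k_{j+1}\le l<k_{j+2}}\frac{\log M_l}{l^2}.
$$
Summing over $j\ge0$ and using \eqref{eq:limit}, we get the asserted estimate. Continuity follows from \eqref{eq:modulus}.

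$(2)$ Put $\theta=1/(1+\beta)$. Suppose $\log M_k\le Ak^\theta$ for all $k$. For small $r$, let $k$ be the integer part of $(|\log r|/A)^{1/\theta}$. Then $r\le1/M_k$, and $(1)$ gives $\omega_E(r)\lesssim k^{\theta-1}\lesssim|\log r|^{-\beta}$. The converse follows from \eqref{eq:Cauchy} with $r=\exp(-k^\theta)$, since $1-\beta\theta=\theta$.
\end{proof}

\subsection{Proofs of Theorem \ref{th:plane} and Corollary \ref{cor:domain}}
The term $n\log\frac1r$ in \eqref{eq:basic} appears because the extension is made at scale $1$, while the mean value inequality is used at scale $r$. In one variable we can spend a part of the equilibrium measure in order to extend at scale $r$.

\begin{proof}[Proof of Theorem \ref{th:plane}]
Put $\alpha=1/m$. Below, $c,C_1,C_2,A$ are positive constants depending only on $m$.

{\it Step 1. Choice of a scale.} Fix $r_0>0$. We may assume $\omega_E(r_0)>0$. By Theorem \ref{th:main}, the function $\omega_E(x)/x^{\alpha/2}$ is continuous for $x>0$ and tends to $0$ as $x\to0$. Let $r$ be a point where it attains its maximum over $(0,r_0]$. Then
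$$
\frac{\omega_E(r_0)}{r_0^\alpha}\le\frac{\omega_E(r)}{r^{\alpha/2}r_0^{\alpha/2}}\le\frac{\omega_E(r)}{r^\alpha},
$$
so it suffices to prove the estimate at $r$. By \eqref{eq:scale} we may assume $r=1$, with $Mr$ as the new $M$. Write $\omega=\omega_E(1)$ and $t=6^{-2m}$. The choice of $r$ gives
\begin{equation}\label{eq:t}
\omega_E(t)\le\omega/6,
\end{equation}
and we have to show $\omega\le AM^{1/m}$.

{\it Step 2. The weight.} Take $a\in E$ and $z_0$ with $|z_0-a|\le1$ and $V_E(z_0)=\omega$. We have $N_a(2)\ge\omega/3$ by \eqref{eq:Harnack}, and $N_a(t)\le\omega/6$ by \eqref{eq:t}. Hence \eqref{eq:Jensen} gives
$$
\mu(D)\ge c\,\omega,\qquad D:=\overline{\mathbb D}_2(a).
$$
Let $\nu=\mu|_D/\mu(D)$ and $U(z)=\int\log|z-\zeta|\,d\nu(\zeta)$. The function $U$ is finite everywhere, because the potential of $\mu$ is. For $s\ge2/(c\omega)$ the measure $s\mu-2\nu$ is nonnegative and has mass $s-2$. By \eqref{eq:potential},
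$$
\psi:=sV_E-2U
$$
is subharmonic and $\psi\le(s-2)\log^+|z|+O(1)$. Let $f$ be the polynomial given by Lemma \ref{lm:OT}. Then $\deg f\le s$. Since $U(z_0)\le\log3$, we have
\begin{equation}\label{eq:fz0}
\log|f(z_0)|\ge s\omega-2\log3.
\end{equation}

{\it Step 3. The norm of $f$ on $E$.} Let $b\in E$ and denote by $\mathcal A[\cdot]$ the area mean over $\mathbb D_t(b)$. The subharmonicity of $\log|f|$, the concavity of the logarithm and \eqref{eq:L2} give
$$
\log|f(b)|\le\mathcal A[\log|f|]\le C_1+s\mathcal A[V_E]+\mathcal A\left[\log(1+|z-z_0|^2)-2U\right].
$$
Here $\mathcal A[V_E]\le\omega/6$ by \eqref{eq:t}. For $\zeta\in D$ we have $|z-z_0|\le|b-\zeta|+4$ on $\mathbb D_t(b)$, and
$$
\mathcal A[\log|z-\zeta|]\ge\max\{\log|b-\zeta|,\ \log t-1/2\}.
$$
Hence the last mean in the preceding estimate is bounded above by a constant depending only on $t$. It follows that $\log\|f\|_E\le s\omega/6+C_2$. Together with \eqref{eq:fz0}, \eqref{eq:Taylor} and \eqref{eq:Markov}, this yields
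$$
\frac56\,s\omega\le Ms^m+C_2+2\log3.
$$
Now take $s=A/\omega$, where $A\ge2/c$ and $5A/6\ge1+C_2+2\log3$. Then $1\le M(A/\omega)^m$, that is, $\omega\le AM^{1/m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domain}]
The map $z\mapsto(z-z_0)^{-1}$ sends $\Omega\setminus\{z_0\}$ conformally onto $\mathbb C\setminus E$ and is bi-Lipschitz near $\partial\Omega$. Moreover, $-g_\Omega(z,z_0)=V_E((z-z_0)^{-1})$. Thus $(1)$ follows from Theorem \ref{th:plane} and \eqref{eq:Cauchy}, and $(2)$ follows from Theorem \ref{th:series}.
\end{proof}

\subsection{Proof of Theorem \ref{th:sharp}}
It suffices to treat $n=2$, for one may then take the product with a closed polydisc. We use many small pieces, which form a norming set for polynomials of low degree but have little effect on psh functions. This idea is borrowed from Sibony's Hartogs domain \cite{Sibony}. All constants below depend only on $m$.

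Put
$$
N_j=2^j,\qquad r_j=jN_j^{-m},\qquad \varepsilon_j=N_jr_j.
$$
As $m>1$, there is $j_0$ such that for $j\ge j_0$,
$$
r_{j+1}\le r_j/2,\qquad \varepsilon_j\le1/2,\qquad \log(1/\varepsilon_j)\asymp j.
$$
For $j\ge j_0$ define
$$
Q_j(w):=\frac{w^{N_j}+1-\varepsilon_j}{\varepsilon_j},\qquad h_j(z,w):=\max\left\{\frac{|z|}{r_j},|Q_j(w)|\right\},\qquad P_j:=\{h_j\le1\}.
$$
Thus $P_j=\overline{\mathbb D}_{r_j}\times A_j$, where the set $A_j:=\{|Q_j|\le1\}$ lies in $\overline{\mathbb D}$ and contains all roots of $w^{N_j}=-1$. Our compact set is
$$
E:=\left(\{0\}\times\overline{\mathbb D}\right)\cup\bigcup_{j\ge j_0}P_j.
$$
In view of Theorem \ref{th:main}, it is enough to prove the following two lemmas.

\begin{lemma}
$M_k(E)\lesssim k^m$.
\end{lemma}

\begin{proof}
Let $p\in\mathcal P_k$ with $\|p\|_E\le1$. Let $J\ge j_0$ be the least index with $N_J\ge8k$, so that $N_J\lesssim k$.

Each point of the unit circle is within arc length $\pi/N_J$ of a root of $w^{N_J}=-1$. Since $\pi k/N_J\le1/2$, Bernstein's inequality $\|q'\|_{\overline{\mathbb D}}\le k\|q\|_{\overline{\mathbb D}}$, applied to $q=p(z,\cdot)$, gives $|p|\le2$ on $\overline{\mathbb D}_{r_J}\times\overline{\mathbb D}$. Hence
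$$
|\partial_zp|\le4/r_J\lesssim k^m,\qquad|\partial_wp|\le2k\qquad\text{on }\overline{\mathbb D}_{r_J/2}\times\overline{\mathbb D}.
$$
This set contains $\{0\}\times\overline{\mathbb D}$ and every $P_j$ with $j>J$.

Now let $j_0\le j\le J$. We claim that
\begin{equation}\label{eq:B}
\log|p|\le B:=1+Ckj/N_j\qquad\text{on }\{h_j\le2\}.
\end{equation}
For $j=j_0$ this holds because $P_{j_0}$ contains a fixed ball. For $j>j_0$ and $h_j(z,w)\le2$, we have $|z|\le r_{j-1}$ and $|w|^{N_j}\le2$. The maximum principle outside $A_{j-1}$ then gives
$$
\log|p(z,w)|\le\frac k{N_{j-1}}\log^+|Q_{j-1}(w)|\le\frac k{N_{j-1}}\log\frac3{\varepsilon_{j-1}},
$$
which proves \eqref{eq:B}.

The function $(z,\xi)\mapsto\max\{\log|p(r_jz,w)|:Q_j(w)=\xi\}$ is psh on $\mathbb C^2$. Its maximum over the bidisc of radius $t$ equals $\max_{\{h_j\le t\}}\log|p|$, and is a convex function of $\log t$. Therefore
$$
\log|p|\le B\,\frac{\log^+h_j}{\log2}\qquad\text{on }\{h_j\le2\}.
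$$
For $|w|\le1+r_j$ we have $|Q_j'(w)|\le e^{\varepsilon_j}/r_j\le2/r_j$. Thus at distance at most $r_j/(2B)$ from $P_j$ we have $h_j\le1+1/B$, and so $\log|p|\le1/\log2$. By Cauchy's estimate,
$$
|\partial_zp|+|\partial_wp|\lesssim B/r_j\lesssim N_j^m+kN_j^{m-1}\lesssim k^m\qquad\text{on }P_j. \qedhere
$$
\end{proof}

\begin{lemma}
$\omega_E(r)\gtrsim r^{1/m}|\log r|^{1-1/m}$ for $0<r\le1/2$.
\end{lemma}

\begin{proof}
The polynomial $q_j(w):=(1+w^{N_j})/2$ satisfies $q_j(1)=1$, $|q_j|\le1$ on $\overline{\mathbb D}$, and $|q_j|\le\varepsilon_j$ on $A_j$. Given $l\ge j_0$, set
$$
u(z,w):=\log\frac{|z|}{r_{l+1}}+\sum_{j=j_0}^lc_j\log|q_j(w)|,\qquad c_j:=\frac{\log(r_j/r_{l+1})}{\log(1/\varepsilon_j)}\lesssim\frac{l+1-j}j.
$$
All terms of the sum are nonpositive on $E$. On $P_j$ with $j\le l$, the $j$-th term is at most $-\log(r_j/r_{l+1})$, so that $u\le0$ there. On the rest of $E$ we have $|z|\le r_{l+1}$. Hence $u|_E\le0$.

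Moreover $u/d\in\mathcal L$, where $d:=1+\sum_jc_jN_j$. Writing $i=l-j$ and using $l/j\le i+1$, we get
$$
d\lesssim1+\frac{2^l}l\sum_{i\ge0}(i+1)^22^{-i}\lesssim\frac{2^l}l.
$$
Since $(0,1)\in E$ and $u(r_l,1)\ge\log2$, we conclude that
$$
\omega_E(r_l)\ge V_E(r_l,1)\gtrsim l\,2^{-l}\asymp r_l^{1/m}|\log r_l|^{1-1/m}.
$$
The lemma follows, because $\omega_E$ is nondecreasing and $r_{l+1}\asymp r_l$.
\end{proof}

\section{Capacity densities}

The one-variable estimates of this section are versions of those in \cite{CT} and \cite{Chen}. We include proofs because the constants have to be uniform.

\begin{proof}[Proof of Theorem \ref{th:slice}]
By Theorem \ref{th:main}, it suffices to show that $E$ is a Markov set. Let $p\in\mathcal P_d$ with $\|p\|_E\le1$. Fix $a\in E$ and $i$, and set
$$
u(\zeta):=d^{-1}\log^+|p(a+\zeta v_i)|,\qquad T(t):=\max_{|\zeta|\le t}u(\zeta).
$$
The function $u$ is continuous and subharmonic, and it vanishes on $F_i$. The hypothesis for $k=k_0$ shows that $F_i\cap\overline{\mathbb D}$ has capacity at least $\varepsilon\lambda^{k_0}$. Comparing $u$ with the Green function of this set, we get
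$$
T(1)\le\log\frac2{\varepsilon\lambda^{k_0}}.
$$

Let $j\in\mathcal N_0^k(F_i,\varepsilon,\lambda)$, $t=\lambda^j$ and $K=F_i\cap\overline{\mathbb D}_t$. Let $\nu$ be the (logarithmic) equilibrium measure of $K$, and put
$$
G:=-\int g_{\mathbb D_{t/\lambda}}(\cdot,x)\,d\nu(x).
$$
Frostman's theorem and the formula for the Green function of a disc give
$$
G\le A:=\log\frac2{\varepsilon\lambda}\ \ \text{on }\mathbb D_{t/\lambda},\qquad G\ge b:=\log\frac{1+\lambda^2}{2\lambda}>0\ \ \text{on }\overline{\mathbb D}_t.
$$
The maximum principle on $\mathbb D_{t/\lambda}\setminus K$ yields $u\le(1-G/A)\,T(t/\lambda)$. Hence
$$
T(\lambda^j)\le(1-b/A)\,T(\lambda^{j-1}).
$$
For $k\ge k_0$ this holds for at least $ck$ indices $j\le k$. Thus $T(t)\le Ct^\alpha$ for $0<t\le1$, where $C,\alpha>0$ depend only on $\varepsilon,c,\lambda,k_0$. Cauchy's estimate on the disc of radius $d^{-1/\alpha}$ gives
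$$
|\partial_{v_i}p(a)|\le e^Cd^{1/\alpha}.
$$
By Cramer's rule, every unit vector is a linear combination of $v_1,\dots,v_n$ with coefficients of modulus at most $1/\varepsilon$. Therefore $M_d\le n\varepsilon^{-1}e^Cd^{1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:real}]
Since $\partial E=E$, the sufficiency is contained in the previous proof.

Suppose that $E$ is a Markov set. By Theorem \ref{th:main} there is $\alpha>0$ with $N_a(t)\lesssim t^\alpha$ for all $a\in E$ and $t\le1$. As $E\subset\mathbb R$, \eqref{eq:potential} gives
$$
h(t):=V_E(a+it)=\frac12\int\log\left(1+\frac{t^2}{(x-a)^2}\right)d\mu(x).
$$
Hence $h(2t)\le4h(t)$. We also have $N_a(t)\le h(t)\le3N_a(2t)$, by \eqref{eq:N} and \eqref{eq:Harnack}. It follows that
\begin{equation}\label{eq:doubling}
N_a(2t)\le16\,h(t/2)\le48N_a(t),
\end{equation}
and that $N_a(1/2)\ge h(1/4)/3\ge c_0$, where $c_0>0$ depends only on $\mathrm{diam}\,E$.

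Suppose that $K:=E\cap\overline{\mathbb D}_t(a)$ has capacity less than $\varepsilon t$, where $0<\varepsilon<1$. Let $H$ be as in \eqref{eq:Harnack}. For $z,x\in K$ we have $-g_{\mathbb D_{2t}(a)}(z,x)\ge\log(t/|z-x|)$, so the Riesz decomposition gives
$$
\int_K\log\frac t{|z-x|}\,d\mu(x)\le H(z)-V_E(z)\le3N_a(2t),\qquad z\in K.
$$
We integrate this against $\mu|_K$. By the definition of the logarithmic capacity and \eqref{eq:doubling},
$$
\mu(K)\,|\log\varepsilon|\le3N_a(2t)\le144N_a(t).
$$
Fix $\varepsilon$ so small that $1-144/|\log\varepsilon|\ge2^{-\alpha/2}$. Then \eqref{eq:Jensen} yields
\begin{equation}\label{eq:slow}
N_a(t/2)\ge2^{-\alpha/2}N_a(t).
\end{equation}

Now let $t=2^{-j}$, $1\le j\le k$. We use \eqref{eq:slow} when $j\notin\mathcal N_a^k(E,\varepsilon,1/2)$, and \eqref{eq:doubling} otherwise. This gives
$$
c_0\,2^{-\alpha k/2}\,48^{-|\mathcal N_a^k(E,\varepsilon,1/2)|}\le N_a(2^{-k-1})\lesssim2^{-\alpha k}
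$$
uniformly in $a$. Therefore
$$
\mathcal D_W(E,\varepsilon,1/2)\ge\frac{\alpha\log2}{2\log48}>0. \qedhere
$$
\end{proof}

\section{A lower bound of the Bergman distance}

Let $K_\Omega$ be the Bergman kernel of $\Omega$, and let $\|\cdot\|$ be the norm of $L^2(\Omega)$. Kobayashi's embedding into projective Hilbert space (cf. \cite{Ko}) gives
\begin{equation}\label{eq:Ko}
d_B(w,w')\ge\arccos\frac{|K_\Omega(w',w)|}{\sqrt{K_\Omega(w)K_\Omega(w')}}.
\end{equation}
We say that a radius $0<s\le1/4$ is {\it admissible} at $a\in\partial\Omega$ if $\mathcal C_l(\overline{\mathbb D}_s(a)\setminus\Omega)\ge\varepsilon s^\gamma$. The constants in the next lemma depend only on $\varepsilon$, $\gamma$ and $\mathrm{diam}\,\Omega$.

\begin{lemma}\label{lm:sep}
There exists $A\ge8$ with the following property. If $s$ and $s'\le s^A$ are admissible at $a$, and $w,w'\in\Omega$ satisfy $|w-a|=2s$ and $|w'-a|=2s'$, then $d_B(w,w')\ge1$.
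\end{lemma}

\begin{proof}
We may assume $a=0$. Following Zwonek \cite{Zw}, consider $h(\zeta)=\int(\zeta-x)^{-1}d\nu(x)$, where $\nu$ is the equilibrium measure of $\overline{\mathbb D}_s\setminus\Omega$. We have $\mathrm{Re}\,(wh(w))\ge2/3$. Since
$$
\int_\Omega\frac{dV(\zeta)}{|\zeta-x||\zeta-y|}\lesssim\log\frac1{|x-y|},\qquad x,y\in\overline{\mathbb D}_s,
$$
we also have $\|h\|^2\lesssim-\log\mathcal C_l(\overline{\mathbb D}_s\setminus\Omega)\lesssim|\log s|$. The same applies to $s'$, so that
\begin{equation}\label{eq:K}
K_\Omega(w)\gtrsim\frac1{s^2|\log s|},\qquad K_\Omega(w')\gtrsim\frac1{s'^2|\log s'|}\gtrsim s^{-A}.
\end{equation}

Let $Tv(z)=\frac1\pi\int v(\zeta)(z-\zeta)^{-1}dV(\zeta)$ be the Cauchy transform, so that $\bar\partial Tv=v$. It is bounded from $L^2(\Omega)$ to $W^{1,2}(\mathbb D)$. The classical Hardy--Leray inequality states that
$$
\int_{\mathbb D_{1/2}}\frac{|F|^2}{|\zeta|^2\log^2|\zeta|}\lesssim\|F\|^2_{W^{1,2}(\mathbb D)}.
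$$
By duality, we obtain for $v\in L^2$ supported in $\mathbb D_{1/2}$
\begin{equation}\label{eq:T}
\|Tv\|^2\lesssim\int|v|^2|\zeta|^2\log^2|\zeta|.
\end{equation}

Let $\eta=0$ for $|\zeta|\ge s^2$ and $\eta=1$ for $|\zeta|\le s^{A/2}$, and let $\eta$ be affine in $\log|\log|\zeta||$ in between. Then
$$
\left|\frac{\partial\eta}{\partial\bar\zeta}\right|\le\frac\theta{|\zeta|\,|\log|\zeta||},\qquad\theta:=\frac1{\log(A/4)}.
$$
Let $f=K_\Omega(\cdot,w)/\sqrt{K_\Omega(w)}$, extended by zero outside $\Omega$. Put $v=f\,\partial\eta/\partial\bar\zeta$ and $u=Tv$. By \eqref{eq:T} we have $\|u\|\lesssim\theta$, and the Cauchy--Schwarz inequality gives $\int|v|\lesssim\theta|\log s|^{-1/2}$. The support of $v$ has distance at least $s$ from $w$ and at least $s^{A/2}/2$ from $w'$. Hence \eqref{eq:K} implies
$$
|u(w)|\lesssim\theta\sqrt{K_\Omega(w)},\qquad|u(w')|\lesssim\theta\sqrt{K_\Omega(w')}.
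$$

Both $(1-\eta)f+u$ and $\eta f-u$ are holomorphic on $\Omega$. We evaluate the first at $w$ and the second at $w'$, and use the extremal property of $K_\Omega$. This gives
$$
1\le\|(1-\eta)f\|+C\theta,\qquad\frac{|f(w')|}{\sqrt{K_\Omega(w')}}\le\|\eta f\|+C\theta.
$$
Since $\|\eta f\|^2+\|(1-\eta)f\|^2\le1$, the first inequality yields $\|\eta f\|^2\le2C\theta$. Thus $|f(w')|\le\frac12\sqrt{K_\Omega(w')}$ if $A$ is large enough, and \eqref{eq:Ko} gives $d_B(w,w')\ge\pi/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dist}]
Let $z$ be close to $\partial\Omega$ and let $a\in\partial\Omega$ be a nearest point. Let $k$ be the largest integer with $2\lambda^k\ge\delta_\Omega(z)$.

Each interval $[A^i,A^{i+1})$ contributes at most $1+\log A$ to the harmonic series. By the hypothesis, the number of these intervals which meet $\mathcal N_a^k(\Omega^c,\varepsilon,\lambda,\gamma)$ is therefore $\gtrsim\log k$, uniformly in $a$. We discard a bounded number of them and keep every second one of the rest. In this way we find indices $j_1<\dots<j_q$ in $\mathcal N_a^k(\Omega^c,\varepsilon,\lambda,\gamma)$ such that
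$$
q\gtrsim\log k,\qquad j_{i+1}\ge Aj_i,\qquad2\lambda^{j_1}<\min\{1/2,\delta_\Omega(z_0)\}.
$$
Every curve in $\Omega$ from $z_0$ to $z$ meets the circles $|\zeta-a|=2\lambda^{j_i}$ one after another. By Lemma \ref{lm:sep}, its Bergman length is at least $q-1$. Since $k\asymp|\log\delta_\Omega(z)|$, the theorem follows.
\end{proof}

\end{document}
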